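\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\Po}{\mathcal P}
\newcommand{\reg}{{\rm reg}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Commuting polarized endomorphisms]{On commuting polarized endomorphisms and their Poincar\'e functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be commuting polarized endomorphisms of a complex projective variety, for example of $\C\PP^k$. We extend the theorem of Ritt on commuting rational functions to such pairs, with no restriction on the dimension or on the degrees. Up to iteration and a generically finite semiconjugacy, $f$ and $g$ act on a fibre bundle over an abelian variety whose structure group is a torus, and on the fibre they either coincide or are power maps of a toric variety. For $\C\PP^k$, this settles the case of multiplicatively dependent degrees, which is excluded from the theorem of Dinh and Sibony. As an application, we show that a Poincar\'e function $\C\to\C\PP^k$ with two multiplicatively independent multipliers is expressed through theta functions and exponentials.
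\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible complex projective variety of dimension $k\geq 1$. A morphism $f:X\to X$ is called {\it polarized} if $f^*H$ is numerically equivalent to $dH$ for an ample divisor $H$ and an integer $d\geq 2$. Such a morphism is finite of degree $d^k$, and we call $d$ its {\it weight}. The basic examples are the non-invertible surjective endomorphisms of $\C\PP^k$ and their restrictions to invariant subvarieties. By a {\it Poincar\'e function} of $f$ with multiplier $\lambda$, $|\lambda|>1$, we mean a non-constant holomorphic map $\Po:\C\to X$ satisfying
$$\Po(\lambda z)=f\circ \Po(z).$$
In the language of Poincar\'e \cite{poi}, the coordinates of $\Po$ form a system of meromorphic functions with a multiplication theorem.

This paper deals with two related problems: to describe the pairs of commuting polarized endomorphisms, and to describe the functions with two multiplication theorems. The second leads to the first, since two endomorphisms with a common Poincar\'e function commute on the Zariski closure of its image. This closure may be singular and need not be rational, so arbitrary varieties $X$ appear even if one starts with $\C\PP^k$.

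For $X=\C\PP^1$, both problems were solved by Ritt \cite{ritt}, after the work of Fatou and Julia (see also \cite{ere}). Two commuting rational functions of degree at least two either have a common iterate, or are finite quotients of power maps of $\C^*$ or of endomorphisms of an elliptic curve. Pakovich \cite{pak} refined this theorem by describing all algebraic dependencies between two Poincar\'e functions of non-special rational functions.

Less is known for $k>1$. Commuting polynomial maps attached to root systems were studied by Veselov \cite{ves}, and commuting polynomial maps of $\C^2$ that extend to $\C\PP^2$ were classified by Dinh \cite{dinh}. The principal general result is due to Dinh and Sibony \cite{ds}. It states that commuting endomorphisms of $\C\PP^k$ whose weights are {\it multiplicatively independent} are quotients of affine maps of $\C^k$ by a discrete affine group. The remaining case of dependent weights was solved by Kaufmann \cite{kau} for $k=2$. Commuting skew products were recently investigated by Nie and Zhao \cite{nz}.

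As far as we know, the case of dependent weights has been open for every $k\geq 3$. Here the answer cannot have the same form as for $k=1$. Indeed, let $R_1,R_2:\C^2\to\C^2$ be commuting homogeneous lifts of the Latt\`es maps of degree five defined by the multipliers $2+i$ and $2-i$ on $\C/\Z[i]$. Let $h:\C^{k-1}\to\C^{k-1}$ be {\it any} homogeneous polynomial map of degree five with $h^{-1}(0)=\{0\}$. Then
\begin{equation}\label{join}
f=[R_1(x):h(y)],\qquad g=[R_2(x):h(y)]
\end{equation}
are commuting endomorphisms of $\C\PP^k$ without a common iterate, although their dynamics contains that of $h$.

The general construction behind \eqref{join} is as follows. By a {\it torsor} we mean a principal bundle $\T\to B$ under a torus $T=(\C^*)^r$ over an abelian variety $B$. We allow $T$ and $B$ to be trivial. A {\it multiplication of weight $d$} is a morphism $f_\T:\T\to\T$ that satisfies $f_\T(xt)=f_\T(x)t^d$ for $t\in T$ and induces a polarized endomorphism of weight $d$ on $B$. (The identity map of a point is regarded as polarized of every weight.) Suppose that $T$ acts faithfully on a normal projective variety $F$, and that $f_F$ is a polarized endomorphism of $F$ of weight $d$ with $f_F(ty)=t^df_F(y)$. Then $(f_\T,f_F)$ induces an endomorphism $[f_\T,f_F]$ of the associated bundle
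$$\T\times^TF=(\T\times F)/\big((xt,y)\sim(x,ty)\big).$$
Our main result says that there is no other source of commuting pairs.

\begin{theorem}\label{main}
Let $f,g$ be commuting polarized endomorphisms of a complex projective variety $X$. Then there exist positive integers $a,b$, a torsor $\T\to B$ with commuting multiplications $f_\T,g_\T$, a variety $F$ with commuting endomorphisms $f_F,g_F$ as above, and a generically finite surjective morphism $\pi$ such that the diagrams
$$
\begin{CD}
\T\times^TF @>[f_\T,f_F]>> \T\times^TF\\
@V\pi VV @VV\pi V\\
X @>f^a>> X,
\end{CD}
\qquad\qquad
\begin{CD}
\T\times^TF @>[g_\T,g_F]>> \T\times^TF\\
@V\pi VV @VV\pi V\\
X @>g^b>> X
\end{CD}
$$
commute and the following holds.
\begin{enumerate}
\item If the weights of $f$ and $g$ are multiplicatively independent, then $F$ is a toric compactification of $T$, and $f_F$, $g_F$ extend power maps of $T$.
\item If the weights are multiplicatively dependent, then $f_F=g_F$.
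\end{enumerate}
\end{theorem}

Conversely, the maps $[f_\T,f_F]$ and $[g_\T,g_F]$ defined by such data commute. Thus, Theorem \ref{main} is a classification up to iteration and generically finite semiconjugacy. We do not list the quotients that are isomorphic to $\C\PP^k$.

For $k=1$, one of the varieties $B$, $F$ is a point, and we recover the Ritt theorem, which is not used in the proof. Part (1) extends the theorem of Dinh and Sibony to all projective varieties, with an algebraic model in place of a transcendental uniformization. Part (2) shows that, for dependent weights, an abelian variety is the only possible reason for the absence of a common iterate. In example \eqref{join}, $B$ is an elliptic curve, $T=\C^*$, $F=\C\PP^{k-1}$, and $f_F=g_F=[x^5:h(y)]$.

The theorem yields the following test for the existence of a common iterate.

\begin{corollary}\label{cor}
Let $f,g$ be commuting polarized endomorphisms of $X$ without a common iterate, and $d$ the weight of $f$. Then there is a proper algebraic subset $Z\subset X$ such that, at every fixed point of $f^n$, $n\geq 1$, outside $Z$, the differential of $f^n$ has an eigenvalue of absolute value $d^{n/2}$ or $d^n$.
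\end{corollary}

It also solves the second problem.

\begin{theorem}\label{poin}
Let $\Po:\C\to\C\PP^k$ be a Poincar\'e function of two polarized endomorphisms $f,g$ of $\C\PP^k$, with multipliers $\lambda_1,\lambda_2$. Then one of the following holds.
\begin{enumerate}
\item There exist $a,b\geq 1$ such that $\lambda_1^a=\lambda_2^b$, and $f^a=g^b$ on the Zariski closure of $\Po(\C)$.
\item There exist positive integers $m,j,l$, an abelian variety $V/\Lambda$, a vector $v\in V$, and $c_1,\dots,c_r\in\C$ such that the affine coordinates of $\Po(z^m)$ are rational expressions in the functions $\exp(c_iz^l)$ and $\vartheta(z^jv)$, where $\vartheta$ runs through the theta functions of $V/\Lambda$.
\end{enumerate}
\end{theorem}

The approach of \cite{ere} and \cite{ds} rests on the symmetries of the equilibrium measure and the Green current near a common fixed point. Ours is different. We find two linearly disjoint towers of finite covers, each of which carries almost all the ramification of a certain larger tower. The ramification indices in these towers are independent random variables that coincide almost surely. Hence they are constant, and this defines an orbifold on which $f$ and $g$ act. We then prove that its fundamental group is virtually nilpotent. This replaces the inequality $\chi(\mathcal O)\geq 0$ for the orbifold of a generalized Latt\`es map (see \cite{pak}, Section 2).

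Several ingredients have known origins. The way to obtain linearly disjoint towers comes from difference algebra and from the theory of Willis (see \cite{ch}, \cite{wil}). The passage from expansion to polynomial growth follows the argument of Franks for expanding maps (see \cite{gro}), with uniform expansion replaced by a volume estimate as in \cite{bd}. The use of the Albanese map to control nilpotent fundamental groups goes back to Campana \cite{cam}. Toric bundles over abelian varieties appear in the work of Moraga, Y\'a\~nez and Yeong \cite{myy} on log Calabi--Yau pairs with a polarized endomorphism, and Section \ref{s41} is close to their result.

The paper is organized as follows. Section \ref{s2} deals with Albanese maps and fundamental groups. In Section \ref{s3}, we construct the orbifold of a commuting pair. In Section \ref{s4}, we prove Theorem \ref{main} and Corollary \ref{cor}. Section \ref{s5} contains the proof of Theorem \ref{poin}.

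\section{Polarized endomorphisms and fundamental groups}\label{s2}

\subsection{Covers and Albanese maps}
A {\it pair} is a normal projective variety $X$ with commuting polarized endomorphisms $f,g$. Their weights are denoted by $d,d'$. A {\it cover} of $(X,f,g)$ is a pair $(X',f',g')$ with a generically finite surjective morphism $\pi:X'\to X$ such that $\pi f'=f^a\pi$ and $\pi g'=g^b\pi$ for some $a,b\geq 1$. The cover is {\it finite} if $\pi$ is finite. Polarized endomorphisms lift to the normalization. Thus, in proving Theorem \ref{main}, we may assume that $X$ is normal and replace it by any cover.

\begin{lemma}\label{common}
For every pair, there is an ample divisor $H$ with $f^*H\equiv dH$ and $g^*H\equiv d'H$.
\end{lemma}

\begin{proof}
Each of the operators $f^*/d$, $g^*/d'$ on $N^1(X)_\R$ maps the nef cone onto itself and fixes an interior point, so its positive and negative powers are bounded. Since the operators commute, they generate a relatively compact group. Averaging over its closure gives a fixed ample class. The fixed subspace is defined over $\Q$, so it contains an integral ample class.
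\end{proof}

Below, $H$ always denotes such a divisor. For a Weil divisor $E$, we have $f^*E\cdot H^{k-1}=d\,E\cdot H^{k-1}$. If $D$ is a reduced divisor with $f^{-1}(D)\subset D$, then $f^{-1}$ permutes the components of $D$. Therefore, after replacing $f$ by an iterate, $f^*E=dE$ for each component $E$ of $D$.

For a torsor $\T$, we set $\overline\T=\T\times^T(\C\PP^1)^r$. A multiplication of weight $d$ is finite and \'etale of degree $d^{\dim\T}$. It extends to a polarized endomorphism of $\overline\T$ of weight $d$. Indeed, the boundary divisor is relatively ample over $B$, and its pull-back is $d$ times itself.

\begin{lemma}\label{etale}
Let $Y\to\T$ be a finite surjective morphism from a normal variety to a torsor. Assume that some multiplication $f$ of $\T$ lifts to $Y$. Then $Y\to\T$ is \'etale, $Y$ is a torsor, and all lifts of multiplications to $Y$ are multiplications.
\end{lemma}

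\begin{proof}
Let $f_Y$ be the lift and $n=\dim\T$. For a prime divisor $E\subset Y$, denote by $e(E)$ its ramification index over $\T$, and by $m(E)$ the ramification index of $f_Y$ along $E$. Since $f$ is \'etale, $e(E)=m(E)\,e(f_Y(E))$. Thus, the union of the ramified divisors contains its preimage. If $e(E)>1$, then after an iteration $f_Y^{-1}(E)=E$ and $m(E)=1$. Hence $f_Y|_E$ has degree $d^n$, and so does the restriction of $f$ to the image of $E$. But the latter degree is $d^{n-1}$, since $f$ is polarized on $\overline\T$. By the purity of the branch locus, we conclude that $Y\to\T$ is \'etale.

The group $\pi_1(\T)$ is a central extension of $\pi_1(B)$ by $\pi_1(T)$. The torus $T'$ covering $T$ with $\pi_1(T')=\pi_1(T)\cap\pi_1(Y)$ acts freely on $Y$. The quotient is a finite \'etale cover of $B$, hence an abelian variety. Finally, for a lift $h$ of a multiplication of weight $q$, the maps $h(yt)$ and $h(y)t^q$ on $Y\times T'$ lift the same map and agree for $t=1$, so they coincide.
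\end{proof}

By the {\it Albanese map} $\alpha:X\dashrightarrow A$ we mean that of a resolution of $X$. The next lemma is essentially known (cf. \cite{nakz}).

\begin{lemma}\label{alb}
For every pair, $\alpha$ is dominant and $\C(A)$ is algebraically closed in $\C(X)$. The induced maps $f_A,g_A$ of $A$ are polarized of weights $d,d'$, and their linear parts divided by $\sqrt d,\sqrt{d'}$ are unitary for a common Hermitian metric. Moreover, every pair has a cover such that the Albanese maps of this cover and of all its finite covers are morphisms.
\end{lemma}

\begin{proof}
For a holomorphic $1$-form $\xi$ on a resolution of $X$, set $\|\xi\|^2=[i\xi\wedge\overline\xi]\cdot H^{k-1}$. This is a positive definite Hermitian form. The projection formula gives $\|f^*\xi\|^2=d\|\xi\|^2$, and similarly for $g$. This proves the claim about linear parts. Averaging as in Lemma \ref{common}, we obtain a common polarization $H_A$ for $f_A$ and $g_A$.

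Let $Z$ be the closure of the image of $\alpha$, and $S$ the identity component of its stabilizer in $A$. By the theorem of Ueno (\cite{ueno}, Theorem 10.9), $Z/S$ is of general type, so it has no self-maps of degree greater than one. The map induced by $f_A$ on $A/S$ is polarized, again by averaging, and preserves $Z/S$. Hence $Z/S$ is a point, and $Z=A$. By Lemma \ref{etale}, the normalization of $A$ in the algebraic closure of $\C(A)$ in $\C(X)$ is an abelian variety. By the universal property, it equals $A$.

Since $\dim A\leq k$, we can choose a cover with the largest possible $\dim A$. Replace it by the normalized graph of its Albanese map, which is polarized by $H+H_A$. Then $\alpha$ is a morphism. For a finite cover $X'$, the map of Albanese varieties $A'\to A$ is finite by the maximality of $\dim A$. Hence the graph of $X'\dashrightarrow A'$ is finite and birational over the normal variety $X'$, and this map is a morphism.
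\end{proof}

\subsection{Invariant coverings}
We use the theorem of Gromov \cite{gro}: a finitely generated group of polynomial growth has a nilpotent subgroup of finite index.

\begin{theorem}\label{nil}
Let $f$ be a polarized endomorphism of $X$, let $U\subset X_\reg$ be a non-empty Zariski open set, and let $p:\wt U\to U$ be a connected Galois covering with group $\Gamma$. Assume that $f:U\cap f^{-1}(U)\to U$ lifts to a continuous map $\wt f:p^{-1}(U\cap f^{-1}(U))\to\wt U$. Then $\Gamma$ is virtually nilpotent.
\end{theorem}

\begin{proof}
Embed $X$ by a multiple of $H$, and let $\omega$ be the Fubini--Study form, scaled so that $\int_X\omega^k=1$. Set $\omega_n=(f^n)^*\omega$, and consider the probability measures $\mu_n=d^{-kn}\omega_n^k$. The letter $C$ will denote constants independent of $n$.

On a resolution of $X$, we have $d^{-1}\omega_1=\omega+dd^cu$ with $u$ smooth. Hence $d^{-n}\omega_n=\omega+dd^cu_n$, where the functions $u_n=\sum_{j<n}d^{-j}u\circ f^j$ are uniformly bounded. Let $s$ be a non-zero section of a multiple of $H$ that vanishes on $X\setminus U$. The Chern--Levine--Nirenberg inequality (\cite{dem}, Chapter III, Section 3) bounds $\int|\log\|s\||\,d\mu_n$ in terms of $\sup|u_n|$, and therefore uniformly in $n$. Consequently, for every $\eta>0$ there is a compact set $Q\subset U$ with $\mu_n(Q)\geq 1-\eta$ for all $n$.

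The group $\Gamma$ is a quotient of $\pi_1(U)$, so it has finitely many generators $\gamma_i$. Fix a small ball $O\subset\wt U$ on which $p$ is injective, and a relatively compact domain $O'\subset\wt U$ with smooth boundary containing $O$ and all $\gamma_iO$. Choose $Q$ for $\eta={\rm vol}(O)/4$. Take smooth functions $h_1,\dots,h_M\geq 0$ whose sum is at most one and equals one on $Q$, such that each $h_j$ has compact support in a ball of $U$. Let $s_j$ be a section of $p$ over this ball.

Fix $n$. For $x\in\wt U$ such that $p(x)$ lies outside a suitable proper algebraic subset, define $m_x\in\ell^1(\Gamma)$ by
$$m_x(\gamma)=d^{-kn}\sum h_j(y),$$
where the sum is taken over the pairs $(y,j)$ with $f^n(y)=p(x)$ and $\wt f^n(s_j(y))=\gamma x$. The support of $m_x$ has at most $Md^{kn}$ elements, and $m_{\gamma_ix}(\gamma)=m_x(\gamma\gamma_i)$. The norm $\|m_x\|\leq 1$ depends only on $p(x)$, and
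$$\int_U(1-\|m_x\|)\,\omega^k=\int\Big(1-\sum_j h_j\Big)d\mu_n\leq\eta.$$
Hence $\|m_x\|\geq 1/2$ on a subset of $O$ of volume at least ${\rm vol}(O)/2$.

The condition $\wt f^n(s_j(y))=\gamma x$ is locally constant along the inverse branches of $f^n$. Thus, each function $x\mapsto m_x(\gamma)$ is smooth where it is defined. Differentiating in $x$ and using the Cauchy--Schwarz inequality, we get
$$\int_U\sum_\gamma|dm_x(\gamma)|_\omega\,\omega^k\leq\sum_j\int|dh_j|_{\omega_n}d\mu_n\leq C\sum_j\Big(d^{-kn}\int i\partial h_j\wedge\overline\partial h_j\wedge\omega_n^{k-1}\Big)^{1/2}.$$
Since $i\partial h_j\wedge\overline\partial h_j\leq C\omega$ and $\int\omega\wedge\omega_n^{k-1}=d^{(k-1)n}$, the right side is at most $Cd^{-n/2}$.

A bounded function that is smooth off a proper analytic subset and has integrable gradient belongs to $W^{1,1}$. We may therefore apply the Poincar\'e inequality on $O'$ to each function $m_x(\gamma)$. Summing over $\gamma$, we obtain
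$$\int_O\sum_i\|m_{\gamma_ix}-m_x\|\,\omega^k\leq Cd^{-n/2}.$$
So there is $m=m_x$ with $\|m\|\geq 1/2$ that is moved by at most $Cd^{-n/2}$ under right translation by any generator.

Let $\Sigma$ be the support of $m$. There is $c>0$, independent of $n$, such that every $\gamma$ of word length at most $cd^{n/2}$ moves $m$ by less than one. For such $\gamma$, the sets $\Sigma$ and $\Sigma\gamma$ intersect, that is, $\gamma\in\Sigma^{-1}\Sigma$. Thus, for every $n$, the ball of radius $cd^{n/2}$ in $\Gamma$ has at most $M^2d^{2kn}$ elements, and $\Gamma$ has polynomial growth.
\end{proof}

\subsection{Nilpotent fundamental groups and torsors}
We need two more general results. By the theorem of Stallings \cite{sta}, a group homomorphism that is bijective on $H_1(\cdot,\Q)$ and surjective on $H_2(\cdot,\Q)$ induces isomorphisms of the successive quotients of the lower central series, tensored with $\Q$. For finitely generated torsion-free nilpotent groups, such a homomorphism is therefore injective with image of finite index. By the results of Deligne \cite{del}, the second cohomology of a smooth variety carries a functorial mixed Hodge structure with weights at least two. Its part of weight two is the image of the second cohomology of a smooth compactification, and the step $F^2$ of its Hodge filtration is the space of logarithmic $2$-forms.

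\begin{proposition}\label{torsor}
Let $(X,f,g)$ be a pair whose Albanese map $\alpha:X\to A$ is a morphism. Let $D$ be a reduced divisor with $f^*E=dE$ and $g^*E=d'E$ for each component $E$. Assume that the fundamental group of $U=X_\reg\setminus D$ is nilpotent and torsion-free. Then there exist a torsor $\T\to A$ and a dominant morphism $\beta:X\setminus D\to\T$ that semiconjugates $f,g$ to multiplications of weights $d,d'$, and maps $\pi_1(U)$ isomorphically onto a subgroup of finite index in $\pi_1(\T)$. If $D=0$, then $\alpha$ induces an isomorphism $\pi_1(X_\reg)\cong\pi_1(A)$.
\end{proposition}

\begin{proof}
Let $\Xi$ be the group of Cartier divisors supported on $D$ whose line bundles are pulled back from $A$, and $E_1,\dots,E_r$ a basis of $\Xi$. Write $E_j={\rm div}(s_j)$, where $s_j$ is a rational section of $\alpha^*L_j$. The line bundle $L_j$ is unique, since $\alpha_*\mathcal O_X=\mathcal O_A$ by Lemma \ref{alb}. Let $\T$ be the product over $A$ of the $\C^*$-bundles attached to the $L_j$, and $\beta=(s_1,\dots,s_r)$. The equality $f^*E_j=dE_j$ gives an isomorphism $L_j^{d}\cong f_A^*L_j$ taking $s_j^d$ to $f^*s_j$. These isomorphisms define a multiplication $f_\T$ with $\beta f=f_\T\beta$. The same applies to $g$.

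Let us show that $\beta$ is dominant. Rational trivializations of the $L_j$ turn the $s_j$ into functions $y_j$ with $f^*y_j\in\C(A)^*y_j^d$. No non-trivial Laurent monomial in the $y_j$ lies in $\C(A)$. Indeed, otherwise a non-zero element of $\Xi$ would be the pull-back of a divisor $E'$ on $A$ with $f_A^*E'=dE'$, which is impossible because $f_A$ is \'etale. Suppose that distinct monomials $z_1,\dots,z_q$ are linearly dependent over $\C(A)$. Applying $(f^n)^*$, we see that so are $z_1^N,\dots,z_q^N$ for all $N=d^n$. Since $\C(A)$ is algebraically closed in $\C(X)$, there is a derivation $\partial$ of $\C(X)$ over $\C(A)$ for which the elements $\partial z_i/z_i$ are distinct. The Wronskian of the $z_i^N$, divided by their product, is a polynomial in $N$ whose leading coefficient is the Vandermonde determinant of these elements. So it is non-zero for large $N$, a contradiction.

We now compare the rational cohomology of $U$ and $\T$. Let $\wh X\to X$ be a resolution that is an isomorphism over $U$ and whose boundary $\wh X\setminus U$ is a divisor with simple normal crossings. The induced map $\wh\alpha:\wh X\to A$ is surjective, so $\wh\alpha^*$ is injective on cohomology. We claim the following.

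\smallskip
$(*)$ {\it If a $\Q$-divisor $\wh E$ supported on the boundary has the class $\wh\alpha^*c$, where $c\in H^2(A,\Q)$, then $\wh E$ is the pull-back of some $\sum m_jE_j\in\Xi_\Q$, and $c=\sum m_jc_1(L_j)$.}
\smallskip

Indeed, $c$ has type $(1,1)$, and ${\rm Pic}^0(\wh X)=\wh\alpha^*{\rm Pic}^0(A)$. Hence a multiple of $\wh E$ is the divisor of a rational section of $\wh\alpha^*L$ for some line bundle $L$ on $A$. The divisor of the same section on $X$ belongs to $\Xi$, and $(*)$ follows.

The quotient $H^1(\T)/H^1(A)$ is the kernel of $c_1:\Xi_\Q\to H^2(A)$. Taking residues identifies $H^1(U)/H^1(A)$ with the space of boundary $\Q$-divisors whose class in $H^2(\wh X)$ vanishes. Thus, $\beta^*$ is bijective on $H^1$, by $(*)$ with $c=0$.

The kernel of $\beta^*:H^2(\T)\to H^2(U)$ is a mixed Hodge substructure. It has $F^2=0$, since a dominant map does not annihilate a non-zero form. By Hodge symmetry, it is pure of type $(1,1)$, so it lies in the image of $H^2(\overline\T)$, which is the image of $H^2(A)$. If $c\in H^2(A)$ vanishes on $U$, then $\wh\alpha^*c$ is the class of a boundary $\Q$-divisor. By $(*)$, the class $c$ is a combination of the $c_1(L_j)$, and so it vanishes on $\T$. Thus, $\beta^*$ is injective on $H^2$.

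Since $\T$ is aspherical and $\pi_1(\T)$ is nilpotent and torsion-free, the theorem of Stallings applies to $\pi_1(U)\to\pi_1(\T)$. If $D=0$, then $\T=A$, and both maps $\pi_1(U)\to\pi_1(\wh X)\to\pi_1(A)$ are surjective.
\end{proof}

\section{The orbifold of a commuting pair}\label{s3}

In this section, $(X,f,g)$ is a pair. We speak of the {\it independent case} if $d$ and $d'$ are multiplicatively independent. In the remaining {\it dependent case}, we pass to iterates and assume that $d=d'$.

\subsection{Ramification in towers}
Let $K=\C(X)$, and let $\Omega$ be the direct limit of copies of $K$ under $(fg)^*$. The maps $f^*,g^*$ extend to commuting automorphisms of $\Omega$. We let $v=(a,b)\in\Z^2$ act as $(f^*)^a(g^*)^b$, and set $\chi(v)=d^a(d')^b$. We write $K_v=v(K)$, and denote by $K_S$ the compositum of the $K_v$ with $v\in S$. If $v-u=(a,b)$ with $a,b\geq 0$, then $K_v\subset K_u$, and this inclusion corresponds to the finite morphism $f^ag^b:X\to X$.

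Call a field $L$ {\it admissible} if $K_v\subset L\subset K_u$ for some $u,v$. Regarding $X$ as a model of $K_v$, let $X_L$ be its normalization in $L$, and $H_L$ the numerical class of the pull-back of $\chi(v)^{-1}H$. Neither depends on $v$. Inclusions of admissible fields give finite morphisms compatible with these classes. Denoting the canonical Weil divisor of $X_L$ by $\kappa_L$, we set
$$\eps(L)=\frac{\kappa_L\cdot H_L^{k-1}}{H_L^k}.$$
Then
\begin{equation}\label{scale}
\eps(v(L))=\chi(v)\,\eps(L).
\end{equation}
By the Hurwitz formula, $\eps(L)\leq\eps(L')$ if $L\subset L'$. Since $\eps(K_{(-n,-n)})\to 0$, it follows that $\eps(L)\leq 0$ for all admissible $L$. For a field $M\subset\Omega$ containing an admissible field, we define $\eps(M)\leq 0$ as the supremum of $\eps$ over its admissible subfields.

Let $L$ be admissible and $E\subset X_L$ a prime divisor. Extend $\ord_E$ to an algebraic closure $\overline\Omega$, and move this extension by an element of ${\rm Gal}(\overline\Omega/L)$ chosen at random with respect to the Haar measure. For $L\subset M\subset\overline\Omega$, the ramification index of $M/L$ at the resulting valuation is a random variable $e_E(M)$ with values in $\{1,2,\dots,\infty\}$. If $M/L$ is finite, then a divisor over $E$ with ramification index $e$ and residue degree $r$ occurs with probability $er/[M:L]$. So the Hurwitz formula reads
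\begin{equation}\label{hur}
\eps(M)=\eps(L)+\sum_{E\subset X_L}\frac{E\cdot H_L^{k-1}}{H_L^k}\ \mathbf E\Big(1-\frac{1}{e_E(M)}\Big),
\end{equation}
where $\mathbf E$ is the expectation. By monotone convergence, \eqref{hur} holds for all $M$ with $L\subset M\subset\Omega$.

If $M^+$ and $M^-$ are linearly disjoint over $L$, then $e_E(M^+)$ and $e_E(M^-)$ are independent. Indeed, $L$-embeddings of the compositum into $\overline\Omega$ correspond bijectively to pairs of $L$-embeddings of $M^+$ and $M^-$.

Set $W=\Z^2$ in the independent case and $W=\Z(1,-1)$ in the dependent case. Let $\Omega'=K_W$.

\begin{lemma}\label{towers}
There exist a finite set $S\subset W$ containing $0$, and fields $M^+,M^-$ between $K_S$ and $\Omega'$, linearly disjoint over $K_S$, such that $\eps(M^+)=\eps(M^-)=\eps(\Omega')$.
\end{lemma}

\begin{proof}
Take a non-zero $v\in W$ and a finite set $S_0\subset W$ containing $0$. For an interval $I\subset\Z$, write $K\langle I\rangle=K_{S_0+Iv}$. The degree of $K\langle[-n,1]\rangle$ over $K\langle[-n,0]\rangle$ does not increase with $n$, so it takes a constant value $s$ for $n\geq N$. Set
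$$S=S_0+\{0,\dots,N\}v,\qquad M^+=K\langle[0,\infty)\rangle,\qquad M^-=K\langle(-\infty,N]\rangle.$$
For all $m,n\geq 0$, the degree of $K\langle[-m,N+n]\rangle$ over $K\langle[-m,N]\rangle$ equals $s^n$. Since it does not depend on $m$, the fields $M^\pm$ are linearly disjoint over $K_S$. It remains to choose $v$ and $S_0$.

In the dependent case, take $v=(1,-1)$ and $S_0=\{0\}$. Every admissible subfield of $\Omega'$ is moved into $M^+$, and also into $M^-$, by suitable multiples of $v$. Since $\chi(v)=1$, the claim follows from \eqref{scale}.

In the independent case, the linear form $\ell=\log\chi$ is injective on $\Z^2$. We claim that
\begin{equation}\label{gen}
K\subset K_G\quad\text{for some finite set } G\subset\{\ell>0\}.
\end{equation}
If this fails, adjoin to $K$ the fields $K_u$ with $u\in[-n,0]^2$, $u\neq0$, in the order of decreasing $\ell(u)$. Each step at least doubles the degree. This gives
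$$(dd')^{kn}=[K_{(-n,-n)}:K]\geq 2^{(n+1)^2-1},$$
which is false for large $n$.

Let $\rho=\max_{u\in G}|u|$. There is $\delta>0$ such that every linear form $\eta$ of norm one close to $\ell/|\ell|$ satisfies $\eta\geq\delta$ on $G$ and $\eta(1,0)>0$. Set $c=(2+2\rho/\delta)^{-1}$. Choose such a form $\eta$ that vanishes on a non-zero $v\in\Z^2$ and is so close to $\ell/|\ell|$ that $|\ell(v)|<c|v|\log d$. Choose $S_0$ so that $S_0+\Z v$ is the set of lattice points in the strip $0\leq\eta\leq\rho$.

Let $\eta(u)<0$. Applying translates of \eqref{gen} repeatedly, we see that $K_u$ lies in the compositum of fields $K_{u'}$ with $u'$ in the strip and $|u'-u|\leq\rho(1+|\eta(u)|/\delta)$. Take
$$u=\pm nv-(m,0),\qquad m=\lfloor cn|v|\rfloor.$$
Then $|u'\mp nv|\leq n|v|/2+\rho$, and hence $K_u\subset M^\pm$ for large $n$. Since $\ell(u)\to-\infty$, formula \eqref{scale} shows that $\eps(M^\pm)=0=\eps(\Omega')$.
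\end{proof}

The field $K_S$ is mapped into itself by $f^*$ and $g^*$, so $X_{K_S}$ is a finite cover of $X$. We replace $X$ by this cover. This changes neither $\Omega$ nor $\Omega'$, and now $K_S=K$. We use the convention that every positive integer, and $\infty$ itself, divides $\infty$.

\begin{proposition}\label{orb}
For every prime divisor $E\subset X$, the variable $e_E(\Omega')$ is almost surely equal to a constant $\nu(E)$. The function $\nu$ has the following properties.
\begin{enumerate}
\item The equality $\nu(E)=1$ holds for all but finitely many $E$.
\item If $m$ is the ramification index of $f$ along $E$, then $\nu(f(E))$ divides $m\,\nu(E)$. The same is true for $g$.
\item In the dependent case, all values of $\nu$ are finite.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $e_E(M^\pm)\leq e_E(\Omega')$, while the sums \eqref{hur} for these three fields are finite and equal. Therefore,
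$$e_E(M^+)=e_E(\Omega')=e_E(M^-)$$
almost surely. Two independent variables that coincide almost surely are constant. The numbers $E\cdot H^{k-1}$ are positive integers, so (1) follows from the convergence of \eqref{hur}.

To prove (2), note that $f^*\Omega'\subset\Omega'$ and that ${\rm Gal}(\overline\Omega/K)$ has finite index in ${\rm Gal}(\overline\Omega/f^*K)$. Hence, at almost every extension of $\ord_E$, the ramification index of $f^*\Omega'/f^*K$ is $\nu(f(E))$, and that of $\Omega'/f^*K$ is $m\,\nu(E)$. The first divides the second.

Let $D$ be the union of the divisors with $\nu=\infty$. By (2), $D$ is totally invariant under $f$ and $g$. Suppose that $d=d'$. The ramification index of $h=f^ag^b$ along a component $E$ of $D$ equals
$$d^{a+b}\,\frac{h(E)\cdot H^{k-1}}{E\cdot H^{k-1}}.$$
Thus, it divides $Cd^{a+b}$ and is at least $d^{a+b}/C$, where $C$ is the product of the degrees of the components of $D$. Fix an extension of $\ord_E$ to $\Omega$. Its restriction to every $K_u$ corresponds to a component of $D$. So the ramification index of each field $K_{(i,-i)}$, $0\leq i\leq n$, over $K_{(n,0)}$ divides $Cd^n$. By Abhyankar's lemma, the index of a compositum is the least common multiple of the indices. Hence the compositum of these fields has index at most $C^2$ over $K$. It follows that $e_E(M^+)\leq C^2$, which contradicts $\nu(E)=\infty$. Thus, $D$ is empty.
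\end{proof}

\subsection{Removing the finite ramification}
A finite morphism of normal varieties is called {\it quasi-\'etale} if it is unramified in codimension one. By purity, it is then \'etale over the smooth locus of its target.

\begin{proposition}\label{red}
Every pair has a finite cover $(X,f,g)$ with a reduced divisor $D$ such that $f^*E=dE$ and $g^*E=d'E$ for each component $E$ of $D$, the group $\pi_1(X_\reg\setminus D)$ is nilpotent and torsion-free, and the following holds.
\begin{enumerate}
\item In the independent case, $f$ is quasi-\'etale over $X\setminus D$.
\item In the dependent case, $d=d'$ and $D=0$. If $Y$ is the normalization of the image of $(f,g):X\to X\times X$, then both projections $Y\to X$ are quasi-\'etale.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with $X$ and $\nu$ from Proposition \ref{orb}. Let $U$ be the complement in $X_\reg$ of the divisors with $\nu>1$. Let $\Gamma$ be the quotient of $\pi_1(U)$ by the relations $\gamma_E^{\nu(E)}=1$, where $\gamma_E$ is a small loop around $E$ and $\nu(E)<\infty$. Subgroups of finite index in $\Gamma$ correspond to finite extensions of $K$ whose ramification indices over each $E$ divide $\nu(E)$. Denote the union of these extensions in $\overline\Omega$ by $K^\sharp$.

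Let $L$ be an admissible field with $K\subset L\subset\Omega'$. Each divisor $E'\subset X_L$ over $E$ occurs with positive probability. So, if $e$ is its ramification index, then $e_{E'}(\Omega')=\nu(E)/e$ almost surely. This has two consequences. First, $\Omega'\subset K^\sharp$, and $\gamma_E$ has order exactly $\nu(E)$ in $\Gamma$. Second, the field $L^\sharp$, defined in the same way from the almost sure indices of $\Omega'/L$, equals $K^\sharp$. For $v\in W$, we have $v(\Omega')=\Omega'$, so these remarks also apply to $K_v$ in place of $K$. Taking $L=KK_v$, we obtain
\begin{equation}\label{sharp}
(K_v)^\sharp=K^\sharp,\qquad v\in W.
\end{equation}

Set $U_1=U\cap f^{-1}(U)$. The kernel of the surjection $\pi_1(U_1)\to\Gamma$ is normally generated by the loops $\gamma_E^{\nu(E)}$, where $E$ runs through the divisors disjoint from $U_1$ with $\nu(E)<\infty$. By Proposition \ref{orb}(2), $f$ takes them to loops that are trivial in $\Gamma$. Hence $f$ induces an endomorphism of $\Gamma$, and lifts to the covering of $U$ with group $\Gamma$. The same holds for $g$. By Theorem \ref{nil}, $\Gamma$ is virtually nilpotent.

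For large $m$, the intersection $N$ of all subgroups of index at most $m$ in $\Gamma$ is nilpotent and torsion-free. It has finite index and is mapped into itself by every endomorphism of $\Gamma$. Let $X'\to X$ be the corresponding finite Galois morphism, with $X'$ normal. Then $f$ and $g$ lift to polarized endomorphisms of $X'$.

We can choose commuting lifts of iterates. Fix a lift $f'$ of $f$. For every lift $g'$ of $g$, the maps $f'g'$ and $g'f'$ differ by a deck transformation, so $f'g'=\Theta(g')f'$ for another lift $\Theta(g')$ of $g$. The map $\Theta$ of the finite set of lifts has a periodic point $g'$, say of period $n$. Then $(f')^n$ and $(g')^n$ commute, and they make $X'$ a finite cover of $X$.

Let $D$ be the reduced preimage in $X'$ of the divisors with $\nu=\infty$. It is totally invariant, and it is empty in the dependent case. Replacing $n$ by a multiple, we obtain the required equalities for its components. Since $N$ is torsion-free, $X'$ has ramification index exactly $\nu(E)$ over each $E$ with $\nu(E)<\infty$. Thus, the conjugates of $\gamma_E^{\nu(E)}$ are precisely the small loops around the divisors of $X'$ over $E$. It follows that $\pi_1(X'_\reg\setminus D)=N$, and that $K^\sharp$ is unramified over $K'=\C(X')$ at all divisors outside $D$.

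Finally, form the direct limit of fields for the new pair. It contains $\Omega$ and carries an action of $n\Z^2$ extending the action on $\Omega$. We regard it as a subfield of $\overline\Omega$. By \eqref{sharp}, $v(K')\subset K^\sharp$ for $v\in nW$. Hence $K'\,v(K')$ is unramified over $K'$ outside $D$. For $v=(-n,0)$, this is (1). In the dependent case, $\C(Y)$ is the compositum of the translates of $K'$ by $(n,0)$ and $(0,n)$, and the choices $v=\pm(n,-n)$ give (2).
\end{proof}

\section{Commuting polarized endomorphisms}\label{s4}

We now prove Theorem \ref{main}. Applying first Lemma \ref{alb} and then Proposition \ref{red}, we may assume that the conclusions of Proposition \ref{red} hold and that $\alpha:X\to A$ is a morphism. In particular, Proposition \ref{torsor} applies.

\subsection{Independent weights}\label{s41}
Let $U=X_\reg\setminus D$, and let $\beta:X\setminus D\to\T$ be given by Proposition \ref{torsor}. The map $f^{-1}(U)\to U$ is \'etale of degree $d^k$, and $f^{-1}(U)$ is an open subset of $U$ whose complement has codimension at least two. Hence $f$ induces an injective endomorphism of $\pi_1(U)$ whose image has index $d^k$. The corresponding index for $f_\T$ and $\pi_1(\T)$ is $d^{\dim\T}$. These indices are equal, because $\pi_1(U)$ has finite index in $\pi_1(\T)$. Therefore, $\dim\T=k$.

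By Lemma \ref{etale}, the normalization of $\T$ in $\C(X)$ is a torsor on which $f$ and $g$ act by multiplications. So we may assume that $\beta$ is a birational map.

Let $Z$ be the normalized graph of $\beta^{-1}:\overline\T\dashrightarrow X$. It is a cover of $X$, and it remains to show that $Z=\T\times^TF$ with $F$ toric. The union of the exceptional divisors of $\rho:Z\to\overline\T$ contains its preimage under $f$. So, after an iteration, $f^*E=dE$ for each such divisor $E$. The product of invariant volume forms on $T$ and on the base defines a form $\xi$ of top degree on $\T$. It has no zeros, it has simple poles along the boundary of $\overline\T$, and $f^*\xi$ is a constant multiple of $\xi$. Hence
$$1+\ord_E\xi=1+\ord_Ef^*\xi=d\,(1+\ord_E\xi),$$
and $\ord_E\xi=-1$. In other words, $E$ has log discrepancy zero with respect to the boundary of $\overline\T$, which has simple normal crossings. Such a valuation is monomial in the local equations of the boundary (see \cite{jm}, Section 5). Thus, it is induced by a toric valuation on $(\C\PP^1)^r$.

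Since $\overline\T$ is smooth, there is an effective exceptional Cartier divisor $E_0$ on $Z$ such that $-E_0$ is $\rho$-ample. For large $m$, the variety $Z$ is the blow-up of the ideal $\rho_*\mathcal O_Z(-mE_0)$. This ideal is defined by inequalities for toric valuations, so it is induced by a $T$-invariant ideal on $(\C\PP^1)^r$. If $F$ is the normalized blow-up of the latter ideal, then $Z=\T\times^TF$. This proves Theorem \ref{main} in the independent case. \qed

\subsection{Dependent weights}
Now $d=d'$ and $D=0$. Write $A=V/\Lambda$. By Proposition \ref{torsor}, $\pi_1(X_\reg)=\Lambda$. Thus, every quasi-\'etale cover of $X$ is pulled back from $A$ and is \'etale, and $\wt X=X\times_AV$ is the universal covering of $X$. We denote its deck transformations by $t_\lambda$, $\lambda\in\Lambda$.

\medskip
\noindent{\it Step 1: an automorphism of $\wt X$.}
By Proposition \ref{red}(2), we have $f=p_1h$ and $g=p_2h$, where $h:X\to Y$ is a morphism and $p_1,p_2:Y\to X$ are \'etale. The lifts of $p_1,p_2$ to universal coverings are isomorphisms. Hence any lifts $\wt f,\wt g:\wt X\to\wt X$ of $f,g$ satisfy
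\begin{equation}\label{theta}
\wt g=\theta\wt f
\end{equation}
for some automorphism $\theta$ of $\wt X$. The same is true for lifts of $f^n$ and $g^n$. Indeed, composing \eqref{theta} on the right with lifts of $f^ig^{n-1-i}$ relates the lifts of $f^ig^{n-i}$ and $f^{i+1}g^{n-i-1}$ for $0\leq i<n$. So we may replace $(f,g)$ by $(f^n,g^n)$.

The fixed points of $f_A$ form a non-empty finite set, which $g_A$ maps into itself. After an iteration and a change of origin, $f_A$ and $g_A$ are therefore given by linear maps $\varphi$ and $\psi$ of $V$. Take $\wt f=(f,\varphi)$ and $\wt g=(g,\psi)$. These maps commute and are surjective. It follows from \eqref{theta} that $\theta$ commutes with $\wt f$ and covers $u=\psi\varphi^{-1}$. The map $u$ is unitary by Lemma \ref{alb} and preserves $\Lambda_\Q$. After a further iteration, no eigenvalue of $u$ other than $1$ is a root of unity.

Write $V=V_0\oplus V_1$, where $V_0$ and $V_1$ are the kernel and the image of $u-1$. Set $\Lambda_0=\varphi(\Lambda\cap V_0)$ and $\Lambda_1=\Lambda\cap V_1$. The lattice $\Lambda_0\oplus\Lambda_1$ is invariant under $\varphi$ and $\psi$, and we replace $X$ by its finite \'etale cover $\wt X/(\Lambda_0\oplus\Lambda_1)$. Then
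$$\alpha=(\alpha_0,\alpha_1):X\to A_0\times A_1,\qquad A_i=V_i/\Lambda_i.$$
The equalities $\wt ft_\lambda=t_{\varphi\lambda}\wt f$ and $\wt gt_\lambda=t_{\psi\lambda}\wt g$, together with \eqref{theta}, show that $\theta$ commutes with $\Lambda_0$. So $\theta,\wt f,\wt g$ act on $X^\flat=\wt X/\Lambda_0=X\times_{A_1}V_1$.

\medskip
\noindent{\it Step 2: the fibres of $\alpha_1$.}
Let $\G$ be the group of automorphisms of $X^\flat$ generated by the maps $\theta^nt_\lambda\theta^{-n}$, where $n\in\Z$ and $\lambda\in\Lambda_1$. The automorphism $\theta$ preserves $\alpha_0$. It also preserves the numerical class of $H$ on the fibres of $X^\flat\to V_1$, by \eqref{theta} and because $f^*H\equiv g^*H$. Hence the elements of $\G$ have these two properties. Moreover, for each $\gamma\in\G$ there is $\gamma'\in\G$ with
\begin{equation}\label{norm}
\wt f\gamma=\gamma'\wt f,
\end{equation}
since this is true for the generators.

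The group $\G$ covers the translations of $V_1$ by the subgroup $\sum_{n\in\Z}u^n\Lambda_1$. This subgroup is dense. Indeed, if $V'$ is the identity component of its closure, then $u$ preserves a lattice in $V_1/V'$ and has bounded powers. So $u$ has finite order on $V_1/V'$, which forces $V'=V_1$.

Over a Zariski open subset of $A_1$, the map $\alpha_1$ is flat with normal fibres, and these fibres are irreducible by Lemma \ref{alb}. Translating by $\G$, we see that this holds over all of $A_1$. Let $F=\alpha_1^{-1}(0)$, regarded also as the fibre of $X^\flat$ over $0$. The restrictions $f_F,g_F,\theta_F$ to $F$ commute, and $g_F=\theta_Ff_F$.

\medskip
\noindent{\it Step 3: a principal bundle.}
Let $\I$ be the set of morphisms $\iota:F\to X$ with the following properties:
\begin{enumerate}
\item[(a)] $\alpha_1\iota$ is constant, $\alpha_0\iota=\alpha_0|_F$, and $\iota^*H\equiv H|_F$;
\item[(b)] for every $n\geq 1$, the map $f^n\iota$ is constant on the fibres of $f_F^n$.
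\end{enumerate}
These are closed conditions in the scheme of morphisms from $F$ to $X$, and (a) fixes the Hilbert polynomial of the graph of $\iota$. Thus, $\I$ with its reduced structure is a scheme of finite type over $A_1$.

By (a), $\iota$ is a finite map of degree one onto a fibre of $\alpha_1$, hence an isomorphism onto it. Since $F$ is normal, (b) means that
$$f^n\iota=\iota_nf_F^n$$
for a unique morphism $\iota_n$. The surjectivity of $f_F$ implies that $\iota_n\in\I$. It follows that the fibre $R$ of $\I$ over $0$ is an algebraic group of automorphisms of $F$, and that $R$ acts simply transitively, by composition on the right, on each non-empty fibre of $\I\to A_1$.

By Step 2 and \eqref{norm}, composition on the left with $\theta$ or with an element of $\G$ is a biholomorphic map of $\I\times_{A_1}V_1$. So the image of $\I$ in $A_1$ is a non-empty constructible set invariant under a dense group of translations, and therefore equals $A_1$. Over a Zariski open subset of $A_1$, the map $\I\to A_1$ is flat with reduced fibres. It is smooth there, since the fibres are homogeneous. Translating by $\G$, we see that it is smooth everywhere. Thus, $\I$ is a principal $R$-bundle, and the evaluation map identifies $\I\times^RF$ with $X$.

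The map $f_\I:\iota\mapsto\iota_1$ is a morphism. Indeed, $(\iota,y)\mapsto f\iota(y)$ is constant on the fibres of the finite surjection ${\rm id}\times f_F$ of the normal scheme $\I\times F$, so it factors through this surjection. The restriction of $f_\I$ to $R$ is a homomorphism $\Phi:R\to R$, and
\begin{equation}\label{equi}
f_Fr=\Phi(r)f_F,\qquad f_\I(\iota r)=f_\I(\iota)\Phi(r),\qquad r\in R.
\end{equation}
The kernel of $\Phi$ consists of deck transformations of $f_F$, so it is finite.

\medskip
\noindent{\it Step 4: the structure group.}
Let $T$ be the identity component of $R$. We show that $T$ is a torus.

The map $X_\reg\to A_1$ is a locally trivial bundle over an aspherical base, so $\pi_1(F_\reg)=\Lambda_0$. Hence $\alpha_0|_F$ is the Albanese map of $F$, and $T$ acts trivially on the Albanese variety, by (a). By the theorem of Nishi and Matsumura \cite{mat}, a connected algebraic group that acts faithfully on a variety and trivially on its Albanese variety is linear. Since $F$ is normal, a multiple of $H$ therefore gives a non-degenerate $T$-equivariant embedding $F\subset\C\PP^N$. We measure degrees of maps $\C\PP^1\to F$ in this embedding.

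Suppose that $T$ contains a non-trivial unipotent one-parameter subgroup $r(s)$, $s\in\C$. For general $y$, the map $s\mapsto r(s)y$ has positive degree. So the map
$$s\mapsto f_F^n(r(s)y)=\Phi^n(r(s))f_F^n(y)$$
has degree at least $d^n$. On the other hand, it is an orbit map of a unipotent one-parameter subgroup, and such a map has degree at most $N$. This contradiction shows that $T$ is a torus.

For a cocharacter $\sigma:\C^*\to T$, let $\|\sigma\|$ be the degree of $s\mapsto\sigma(s)y$ for general $y$. This is the difference between the largest and the smallest weight of $\sigma$ on $\C^{N+1}$. Since the action is faithful, it defines a polyhedral norm on the real span of the cocharacters. By \eqref{equi}, $\|\Phi\sigma\|=d\|\sigma\|$. Thus, $\Phi/d$ is a linear symmetry of a polytope and has finite order.

We keep $\I$ and $R$ fixed and pass to iterates of $f,g,\theta,f_\I,\Phi$. We may then assume that $\Phi(t)=t^d$ on $T$. The element $\theta_F$ belongs to $R$ and is fixed by $\Phi$, since it commutes with $f_F$. Some power of $\theta_F$ lies in $T$, where $\Phi$ has finitely many fixed points. So $\theta_F$ has finite order. After one more iteration, $\theta_F={\rm id}$, that is, $f_F=g_F$.

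\medskip
\noindent{\it Step 5: conclusion.}
Lifting $\iota\in\I$ to $X^\flat$ and using \eqref{theta}, we see that $g\iota=g_\I(\iota)f_F$ for a unique $g_\I(\iota)\in\I$. As in Step 3, $g_\I$ is a morphism, and $g_\I(\iota r)=g_\I(\iota)\Phi(r)$. The maps $f_\I$ and $g_\I$ commute and fix the inclusion $F\subset X$. Hence they preserve the connected component $\T$ of $\I$ containing it.

The quotient $B=\T/T$ is a connected finite \'etale cover of $A_1$, so it is an abelian variety, and the induced maps of $B$ are polarized of weight $d$. Thus, $\T$ is a torsor, and the restrictions $f_\T,g_\T$ are multiplications. The evaluation map $\T\times^TF\to X$ is finite and \'etale, and it semiconjugates $[f_\T,f_F]$ to $f$ and $[g_\T,g_F]$ to $g$. This completes the proof of Theorem \ref{main}. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
Apply Theorem \ref{main}. Choose $Z$ so that $X\setminus Z$ is smooth and $\pi$ is finite and \'etale over it. In case (1), we also require that $\pi^{-1}(X\setminus Z)\subset\T$. Let $x\notin Z$ be a fixed point of $f^n$. The finite set $\pi^{-1}(x)$ contains a point $x'$ fixed by $[f_\T,f_F]^{nm}$ for some $m\geq 1$. The differential of this map at $x'$ is conjugate to the $am$-th power of the differential of $f^n$ at $x$.

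If $\dim B>0$, then the projection to $B$ is a submersion at $x'$, and Lemma \ref{alb} applied to $B$ provides an eigenvalue of absolute value $d^{anm/2}$. If $B$ is a point, then in case (1) all eigenvalues equal $d^{anm}$. In case (2), the above construction gives $f^a=g^b$ when $B$ is a point, contrary to the assumption. \qed

\section{Poincar\'e functions with two multipliers}\label{s5}

\noindent{\it Proof of Theorem \ref{poin}.}
Let $X$ be the Zariski closure of $\Po(\C)$. It is irreducible and invariant under $f$ and $g$, and these maps commute on it. If $\lambda_1$ and $\lambda_2$ are multiplicatively dependent, then (1) holds, since $|\lambda_1|,|\lambda_2|>1$. Assume that they are independent. Apply Theorem \ref{main} to $X$, and replace $f,g,\lambda_1,\lambda_2$ by the corresponding powers. Denote the lifts of $f,g$ to $X'=\T\times^TF$ by $f',g'$.

A small punctured disc around $0$ is mapped by $\Po$ into the open set over which $\pi$ is finite and \'etale. Hence, for a suitable $m$, the germs $Q:(\C,0)\to X'$ with $\pi\circ Q(z)=\Po(z^m)$ form a non-empty finite set. Choose $\mu_i$ with $\mu_i^m=\lambda_i$. The transformations
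$$Q(z)\mapsto f'\circ Q(z/\mu_1),\qquad Q(z)\mapsto g'\circ Q(z/\mu_2)$$
of this set commute, so some of their iterates have a common fixed element. Passing to these iterates, we obtain a Zariski dense germ $Q$ with
$$Q(\mu_1z)=f'\circ Q(z),\qquad Q(\mu_2z)=g'\circ Q(z).$$

We claim that $T$ has a dense orbit in $F$. This needs proof only if $f_F=g_F$. In that case, a $T$-invariant rational function on $F$ defines a rational function $y$ on $X'$ with $y\circ f'=y\circ g'$. Then $y\circ Q$ is invariant under multiplication of $z$ by $\mu_1/\mu_2$, which is not a root of unity. So $y\circ Q$ is constant, and hence so is $y$. The claim follows from the theorem of Rosenlicht, by which rational invariants separate general orbits. Identifying the dense orbit with $T$, we may regard $\T$ as an open subset of $X'$ on which $f'$ acts as a multiplication. Let $d$ be its weight.

Take the image of $Q(0)$ as the origin of $B=V/\Lambda$. Then $f'$ induces a linear map $\varphi$ of $V$, whose eigenvalues have absolute value $\sqrt d$. Let $L_1,\dots,L_r$ be the line bundles defining $\T$. Their Appell--Humbert factors of automorphy (see \cite{mum}, Section 2) give a presentation $\T=(V\times T)/\Lambda$. The multiplication $f'$ provides isomorphisms $L_i^d\cong\varphi^*L_i$. Isomorphic line bundles have the same Appell--Humbert factor, and isomorphisms between them are then constants. Therefore, $f'$ lifts to a map
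$$(w,t)\mapsto(\varphi w,\,t_0t^d),\qquad t_0\in T.$$

Lift $Q$ to $(w(z),t_1(z),\dots,t_r(z))$, where $w$ is holomorphic, $w(0)=0$, and the $t_i$ are non-zero meromorphic germs. We have $w(\mu_1z)=\varphi\,w(z)$. So a non-zero Taylor coefficient of $w$ at $z^j$ is an eigenvector of $\varphi$, and $|\mu_1|^j=\sqrt d$. Hence $w(z)=z^jv$ for some $j\geq 1$ and $v\in V$.

Further, $t_i(\mu_1z)$ is a constant multiple of $t_i(z)^d$. Thus, $t_i$ has neither a zero nor a pole at $0$, and $h_i=\log(t_i/t_i(0))$ satisfies $h_i(\mu_1z)=d\,h_i(z)$. It follows that $h_i=c_iz^l$, with the same $l\geq1$ for all $i$.

Finally, the field $\C(\T)$ is generated by the abelian functions of $w$ and by the products of the coordinates $t_i$ with suitable quotients of theta functions of $w$. Since $\Po(z^m)=\pi\circ Q(z)$, we obtain the required expressions near $0$, and hence on $\C$. \qed

\end{document}
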